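# KOLMOGOROV'S UNIFORM LIMIT THEOREM FOR SYMMETRIC LAWS

Claude

*Autonomous unpublished manuscript*

We determine the order of the best approximation of the convolution power $F^n$ of an arbitrary symmetric distribution $F$ by an infinitely divisible law. On the line, theorems of Arak give an error $O(n^{-1})$ when $n$ is even, but only $O(n^{-2/3})$ when $n$ is odd. We prove that the exact order is $n^{-1}$ for all $n$, and that it remains so in each dimension when the error is measured over all convex sets. No moments are assumed. For odd $n$ the approximation is an explicit translated compound Poisson law, and in general it cannot be chosen symmetric. Parity does affect the rate when the dimension is unrestricted: the dimension-free order over half-spaces is $n^{-1}$ for even $n$ and $n^{-1/2}$ for odd $n$.

**1. Introduction.** We study how closely a sum of $n$ independent symmetric random vectors with a common distribution can be approximated by an infinitely divisible law. Products and powers of measures on $\mathbb R^d$ are convolutions, $\delta_a$ is the unit mass at $a$, $I=\delta_0$, and
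$$\mathrm{CP}(\nu)=\exp\{\nu-\nu(\mathbb R^d)I\}$$
is the compound Poisson law with finite jump measure $\nu$. Kolmogorov [10] discovered that, on the line, the distance from $F^n$ to the set $\mathcal D$ of infinitely divisible laws tends to zero uniformly in $F$. The rate was found by Arak (see [2, 3]), who showed that
$$cn^{-2/3}\le \sup_F\,\inf_{D\in\mathcal D}\,\sup_x|F^n(-\infty,x]-D(-\infty,x]|\le Cn^{-2/3}.\tag{1.1}$$
Here and below, $c,C$ are positive absolute constants and $c(d),C(d)$ depend only on $d$. Their values may change between occurrences.

Let $\mathcal K_d$ be the class of convex Borel sets and $\mathcal H_d$ the class of closed half-spaces in $\mathbb R^d$. For either class $\mathcal C$, put
$$\|\alpha\|_{\mathcal C}=\sup_{K\in\mathcal C}|\alpha(K)|,\qquad \psi(n,\mathcal C)=\sup_{F\text{ symmetric}}\ \inf_{D\in\mathcal D}\|F^n-D\|_{\mathcal C}.$$
The class $\mathcal H_1$ gives the distance in (1.1).

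The symmetric case has a substantial literature, surveyed in [3, 5]. Arak [1] proved that $\|F^n-\mathrm{CP}(nF)\|_{\mathcal H_1}\le C/n$ when the characteristic function of $F$ is nonnegative. Applied to $F^2$, this gives $\psi(n,\mathcal H_1)\le C/n$ for even $n$. For a general symmetric $F$, however, the error of $\mathrm{CP}(nF)$ has exact order $n^{-1/2}$, as shown by Zaitsev [17]. These bounds were extended to multivariate distribution functions by Zaitsev [18, 19], and to polyhedra with a fixed number of faces by Götze and Zaitsev [7, 8], who raise the problem of treating arbitrary convex sets. For odd $n$ we know of no uniform bound better than (1.1), even on the line. The difficulty is periodicity. The law $F^n$ may live on the odd integers, or on a much less regular set, and $F^{n-1}$ on a disjoint one.

In this paper we prove that, for all $n$ and $d$,
$$\frac cn\le\psi(n,\mathcal H_d)\le\psi(n,\mathcal K_d)\le\frac{C(d)}n.\tag{1.2}$$
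For $n=2m+1$ the approximating law is
$$D_a=\delta_a\,\mathrm{CP}(mF^2+F\delta_{-a}),\tag{1.3}$$
where $a$ is a typical point of $F$. Thus the unpaired summand is replaced by a translated accompanying law, a device that goes back to Le Cam [12]. To show that one point $a$ serves for all sets at once, we prove that every finite symmetric measure $\nu$ satisfies
$$\int\|(\delta_u-I)^2\,\mathrm{CP}(\nu)\|_{\mathcal K_d}\,\nu(du)\le C(d).\tag{1.4}$$
It is essential that the supremum over sets is inside the integral.

In Section 2 we show that convex sets, as seen by a sum with random signs, are approximated by partitions of polynomial size. In Section 3 we combine these partitions with hypercontractivity, and use the Palm identity for the Poisson process to obtain (1.4). Section 4 contains a general approximation theorem, the proof of (1.2), and the dimension-free rates for half-spaces.

**2. Partitions of the cube and the index of a class.** Throughout, $\mathcal C$ is $\mathcal K_d$ or $\mathcal H_d$. Both classes are translation invariant, so for finite signed measures
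$$\|\alpha\beta\|_{\mathcal C}\le\|\alpha\|_{\mathcal C}\|\beta\|_{\mathrm{TV}},\qquad\text{where }\|\beta\|_{\mathrm{TV}}=|\beta|(\mathbb R^d).\tag{2.1}$$
The supremum defining $\|\alpha\|_{\mathcal C}$ may be restricted to rational polytopes or rational half-spaces, respectively. The norms integrated below are therefore measurable.

Let $\mu$ be the uniform distribution on $\Omega=\{-1,1\}^k$. Given $u_1,\dots,u_k\in\mathbb R^d$, write
$$S(\varepsilon)=\tfrac12\sum_{i=1}^k\varepsilon_iu_i,\qquad\varepsilon\in\Omega.$$
For a partition $\Pi$ of $\Omega$, let $|\Pi|$ be its number of cells and $P_\Pi$ the corresponding conditional expectation. For $J\subset\{1,\dots,k\}$ put $\chi_J(\varepsilon)=\prod_{i\in J}\varepsilon_i$, and define the noise operator by $T_\rho\chi_J=\rho^{|J|}\chi_J$. We use four standard facts.

(a) If $1\le p<q<\infty$ and $0\le\rho\le\{(p-1)/(q-1)\}^{1/2}$, then $\|T_\rho f\|_q\le\|f\|_p$. This is the hypercontractive inequality; see [14].

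(b) Any $M$ closed half-spaces divide $\mathbb R^d$ into at most $\sum_{i\le d}\binom Mi$ nonempty atoms. This follows from the Sauer–Shelah lemma, since $d+1$ half-spaces cannot realize all membership patterns. The sum is at most $(M+1)^d$, and at most $(eM/d)^d$ when $M\ge d$.

(c) Let $\mathcal A$ be a family of subsets of $\Omega$ of Vapnik–Chervonenkis (VC) dimension at most $d+1$, and let $0<t\le1$. There is a subfamily of at most $C(d)t^{-(d+1)}$ sets such that each $A\in\mathcal A$ satisfies $\mu(A\triangle A')\le t$ for some $A'$ in the subfamily [9].

(d) For such a family, the empirical measure $\mu_M$ of $M$ independent samples from $\mu$ satisfies $\mathbb E\max_{A\in\mathcal A}|\mu_M(A)-\mu(A)|\le C(d)M^{-1/2}$; see [16], Section 8.3.

DEFINITION 2.1. The class $\mathcal C$ has *index* $v\ge1$ if the following holds. For all $k$ and $u_1,\dots,u_k$, every finitely supported probability measure $\pi$ on $\mathcal C$, and every integer $j\ge1$, there is a partition $\Pi$ of $\Omega$ with $|\Pi|\le(e2^j)^v$ and
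$$\int\|\mathbf 1_K(S)-P_\Pi\mathbf 1_K(S)\|_2^2\,\pi(dK)\le(j+1)2^{-j-1}.\tag{2.2}$$

Partitions of polynomial size are familiar for families of finite VC dimension; see Lovász and Szegedy [13]. For half-spaces, an entropy argument gives the form we need.

LEMMA 2.2. *The class $\mathcal H_d$ has index $d$.*

PROOF. Put $M=d2^j$. Let $K_1,\dots,K_M$ have law $\pi$ and $\varepsilon$ have law $\mu$, all independently, and set $Y_t=\mathbf 1_{K_t}(S(\varepsilon))$. By (b), given the half-spaces, $(Y_1,\dots,Y_M)$ takes at most $(e2^j)^d$ values. Its conditional entropy, with natural logarithms, is thus at most $d(j+1)$. By the chain rule there is a $t\le M$ such that
$$\mathrm{Ent}(Y_t\mid Y_1,\dots,Y_{t-1},K_1,\dots,K_M)\le(j+1)2^{-j}.$$
Let $\Pi$ be generated by $Y_1,\dots,Y_{t-1}$. The entropy of an indicator is at least twice its variance, so
$$\mathbb E\|\mathbf 1_{K_t}(S)-P_\Pi\mathbf 1_{K_t}(S)\|_2^2\le(j+1)2^{-j-1}.$$
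Since $K_t$ is independent of $\Pi$, some realization of $\Pi$ satisfies (2.2). □

For $d\ge2$ the class $\mathcal K_d$ has infinite VC dimension, and we must use the additive form of $S$. Given a convex set $K$ and $0<\gamma\le1$, put
$$A_H=\{\varepsilon:S(\varepsilon)\in K\cap H\},\qquad\mathcal A_\gamma=\{A_H:H\in\mathcal H_d,\ \mu(A_H)\le\gamma\},$$
and let $U_\gamma$ be the union of the members of $\mathcal A_\gamma$. The family of all $A_H$ has VC dimension at most $d+1$.

The next lemma is related to the bounds of Fox, Kwan and Spink [6] for sets in convex position, which also rest on finding parallelepipeds. The rounding step is the linear dependence argument of Bárány and Grinberg [4].

LEMMA 2.3. *We have $\mu(U_\gamma)\le C(d)\gamma^{c(d)}$.*

PROOF. Put $p=8(d+1)$ and $\rho_0=(p-1)^{-1/2}$. We first show by chaining that
$$\int\max_{A\in\mathcal A_\gamma}T_\rho\mathbf 1_A\,d\mu\le C(d)\gamma^{1/4},\qquad0\le\rho\le\rho_0.\tag{2.3}$$
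Apply (c) to $\mathcal A_\gamma$ with $t_l=\gamma2^{-l}$, $l\ge0$, and let $A^{(l)}$ be the resulting approximation to $A$. Since $\Omega$ is finite, $A^{(l)}=A$ for large $l$. Hence $\mathbf 1_A\le\sum_{l\ge0}\mathbf 1_{B_l}$, where $B_0=A^{(0)}$ and $B_l=A^{(l)}\triangle A^{(l-1)}$. As $A$ varies, $B_l$ ranges over at most $C(d)t_l^{-2(d+1)}$ sets, each of measure at most $3t_l$. By (a),
$$\int\max_{B_l}T_\rho\mathbf 1_{B_l}\,d\mu\le\Big(\sum_{B_l}\|T_\rho\mathbf 1_{B_l}\|_p^p\Big)^{1/p}\le C(d)t_l^{-1/4}(3t_l)^{1/2}.$$
Summing over $l$ gives (2.3).

Now let $r=\lceil d/\rho_0\rceil$. Give each coordinate $i\le k$ a uniform color $b(i)\in\{1,\dots,r\}$, and let $\varepsilon^{+1},\varepsilon^{-1}$ be uniform on $\Omega$, all independently. For $x\in\{-1,1\}^r$ define $\omega^x\in\Omega$ by $\omega^x_i=\varepsilon_i^{x_{b(i)}}$. Conditioning on the colors and applying the Cauchy–Schwarz inequality once for each color, we get
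$$\mathbb P(\omega^x\in U_\gamma\text{ for all }x)\ge\mu(U_\gamma)^{2^r}.\tag{2.4}$$

For each outcome there are vectors $z,y_1,\dots,y_r$ such that $S(\omega^x)=z+\sum_bx_by_b$ for all $x$. Let $t$ be an extreme point of the nonempty polytope
$$\Big\{t\in[-1,1]^r:\sum_bt_by_b=0\Big\}.$$
At most $d$ coordinates satisfy $|t_b|<1$. Otherwise a linear dependence among the corresponding $y_b$ would allow $t$ to move in two opposite directions. Choose $x\in\{-1,1\}^r$ with $x_b|t_b|=t_b$ for all $b$. If each sign $x_b$ is reversed with probability $|t_b|$, the mean of the resulting point is
$$z+\sum_bx_b(1-2|t_b|)y_b=S(\omega^x).$$
So $S(\omega^x)$ is a convex combination of points $S(\omega^{x'})$ for which $x'$ agrees with $x$ in at most $d$ places.

For each $\omega\in U_\gamma$, fix a set $A(\omega)\in\mathcal A_\gamma$ containing $\omega$. Suppose that the event in (2.4) occurs, take $x$ as above, and write $A(\omega^x)=A_H$. The half-space $H$ contains $S(\omega^x)$, so it contains one of the points $S(\omega^{x'})$ just described. That point also lies in $K$, because $\omega^{x'}\in U_\gamma$. Therefore
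$$\omega^x\in U_\gamma\quad\text{and}\quad\omega^{x'}\in A(\omega^x)\tag{2.5}$$
for some pair $(x,x')$ with at most $d$ agreements.

Consider a fixed pair with $s\le d$ agreements. Independently for each $i$, the signs $\omega_i^x,\omega_i^{x'}$ are the same uniform sign with probability $s/r$, and are independent uniform signs otherwise. The transition operator from $\omega^x$ to $\omega^{x'}$ is thus $T_{s/r}$, and $s/r\le\rho_0$. By (2.3), the event (2.5) has probability at most $C(d)\gamma^{1/4}$. A union bound over the pairs gives $\mu(U_\gamma)^{2^r}\le4^rC(d)\gamma^{1/4}$. □

LEMMA 2.4. *The class $\mathcal K_d$ has a finite index $v(d)$.*

PROOF. Let $\omega_1,\dots,\omega_M$ be independent samples from $\mu$, and put $\gamma=M^{-1/4}$. For a convex set $K$, let $K'\subset K$ be the convex hull of those $S(\omega_l)$ that lie in $K$.

If $S(\varepsilon)\in K\setminus K'$, some closed half-space $H$ contains $S(\varepsilon)$ and misses $K'$. Then $\varepsilon\in A_H$ and $\mu_M(A_H)=0$. Hence either $\varepsilon\in U_\gamma$, or $\max_H|\mu_M(A_H)-\mu(A_H)|>\gamma$. Lemma 2.3, (d) and Markov's inequality give
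$$\mathbb E\,\mu(S\in K\setminus K')\le C(d)M^{-c(d)}.\tag{2.6}$$

There are at most $M^{d+1}$ simplices, of any dimension, with vertices among the $S(\omega_l)$. Each is an intersection of at most $2d$ closed half-spaces. Let $\Pi$ be generated by their preimages under $S$. This partition does not depend on $K$, and $|\Pi|\le(2dM^{d+1}+1)^d$ by (b). By Carathéodory's theorem, $K'$ is a union of such simplices, so $\mathbf 1_{K'}(S)$ is $\Pi$-measurable and
$$\|\mathbf 1_K(S)-P_\Pi\mathbf 1_K(S)\|_2^2\le\mu(S\in K\setminus K').$$
Take $M=2^{aj}$, with the integer $a=a(d)$ so large that the right side of (2.6) is at most $2^{-j}$ for all $j\ge1$. Integrating against $\pi$, we find a realization of $\Pi$ that satisfies (2.2). It has at most $(e2^j)^{v(d)}$ cells for a suitable $v(d)$. □

**3. Second differences and smoothness estimates.** In this section $\mathcal C$ has index $v$. For $u\in\mathbb R^d$ define
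$$L_u=\tfrac14(2I+\delta_u+\delta_{-u}),\qquad N_u=I-L_u=-\tfrac14\delta_{-u}(\delta_u-I)^2.$$
Given $u_1,\dots,u_k$, put
$$R_J=\prod_{i\in J}N_{u_i}\prod_{i\notin J}L_{u_i},\qquad f_K(\varepsilon,\eta)=\mathbf 1_K(S(\varepsilon)+S(\eta)).$$
For independent uniform signs, $(\varepsilon_i+\eta_i)u_i/2$ has law $L_{u_i}$, and weighting by $\varepsilon_i\eta_i$ changes this law into $-N_{u_i}$. Hence, with the inner product of $L^2(\mu\otimes\mu)$,
$$R_J(K)=(-1)^{|J|}\langle f_K,\chi_J\otimes\chi_J\rangle.\tag{3.1}$$

We need a two-variable form of Definition 2.1. For every finitely supported $\pi$ and every $j\ge1$, there is a partition with at most $(e2^j)^v$ cells whose conditional expectation $P$ satisfies
$$\int\|f_K-(P\otimes P)f_K\|_2^2\,\pi(dK)\le(j+1)2^{-j}.\tag{3.2}$$
To see this, apply the definition to the law of $K-S(\eta)$, where $K$ and $\eta$ are independent with laws $\pi$ and $\mu$. This bounds the mean of $\|f_K-(P\otimes\mathrm{Id})f_K\|_2^2$ by $(j+1)2^{-j-1}$. The same bound holds for $\mathrm{Id}\otimes P$, since $f_K$ is symmetric in its arguments. Now use the orthogonal decomposition
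$$f-(P\otimes P)f=\{f-(P\otimes\mathrm{Id})f\}+(P\otimes\mathrm{Id})\{f-(\mathrm{Id}\otimes P)f\}.$$

The following is our basic estimate. It allows a different set $K$ for each $J$.

LEMMA 3.1. *Write $|J|_*=\min(|J|,k-|J|)$. For all $u_1,\dots,u_k\in\mathbb R^d$,*
$$\sum_{J\ne\varnothing}(32v)^{-|J|_*}\|R_J\|_{\mathcal C}\le600.$$

PROOF. Put $\rho=1/(32v)$. Call the sum $B$, and assume that $B>0$. The measure $R_J$ has finite support, so its norm is attained at some $K_J\in\mathcal C$. Write $f_J=f_{K_J}$, and give $J$ the probability
$$\pi_J=\rho^{|J|_*}\|R_J\|_{\mathcal C}/B.$$
For $j\ge1$ let $\Pi_j$ be a partition satisfying (3.2) for the law of $K_J$, and let $\Pi_0$ be trivial. Put $P_j=P_{\Pi_j}$ and $f_{J,j}=(P_j\otimes P_j)f_J$. Call $J\ne\varnothing$ *good* if
$$\|f_J-f_{J,j}\|_2\le5\cdot2^{-j/4}\qquad\text{for all }j\ge0.$$
The condition for $j=0$ always holds. By Markov's inequality, the sets that are not good have total probability at most
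$$\frac1{25}\sum_{j\ge1}(j+1)2^{-j/2}<\frac12.$$
Consequently,
$$B\le2\sum_{J\text{ good}}\rho^{|J|_*}\|R_J\|_{\mathcal C}.\tag{3.3}$$

For $j\ge1$ let $\Pi_j'$ be generated by $\Pi_j$, $\Pi_{j-1}$ and the parity $\chi_{\{1,\dots,k\}}$, and put $Q_j=P_{\Pi_j'}$. Then $|\Pi_j'|\le2(e2^j)^{2v}$. If $J$ is good, then $f_{J,j}\to f_J$. Moreover $f_{J,j}-f_{J,j-1}$ is fixed by $Q_j\otimes Q_j$ and has norm at most $11\cdot2^{-j/4}$. The constant $f_{J,0}$ is orthogonal to $\chi_J\otimes\chi_J$, so (3.1) gives
$$\|R_J\|_{\mathcal C}=\Big|\sum_{j\ge1}\langle f_{J,j}-f_{J,j-1},Q_j\chi_J\otimes Q_j\chi_J\rangle\Big|\le11\sum_{j\ge1}2^{-j/4}\|Q_j\chi_J\|_2^2.\tag{3.4}$$

By (a), with $p=1+\rho$ and $q=2$, and then by concavity,
$$\sum_J\rho^{|J|}\|Q_j\chi_J\|_2^2=\sum_{A\in\Pi_j'}\frac{\|T_{\sqrt\rho}\mathbf 1_A\|_2^2}{\mu(A)}\le\sum_{A\in\Pi_j'}\mu(A)^{(1-\rho)/(1+\rho)}\le|\Pi_j'|^{2\rho}.$$
The last quantity is at most $2^{1/16}(e2^j)^{1/8}\le1.2\cdot2^{j/8}$. The parity is $\Pi_j'$-measurable, so $\|Q_j\chi_J\|_2$ is unchanged when $J$ is replaced by its complement. Therefore
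$$\sum_J\rho^{|J|_*}\|Q_j\chi_J\|_2^2\le2.4\cdot2^{j/8}.$$
Combining this with (3.3) and (3.4) yields $B\le2\cdot11\cdot2.4\sum_{j\ge1}2^{-j/8}<600$. □

The terms with $|J|=1$ give (1.4).

LEMMA 3.2. *For every finite symmetric measure $\nu$ on $\mathbb R^d$,*
$$\int\|(\delta_u-I)^2\,\mathrm{CP}(\nu)\|_{\mathcal C}\,\nu(du)\le Cv.$$

PROOF. Let $u_1,\dots,u_k$ be the points, with multiplicity, of a Poisson process of intensity $2\nu$. By symmetry of $\nu$,
$$\mathbb E\prod_iL_{u_i}=\exp\Big\{2\int(L_u-I)\,\nu(du)\Big\}=\mathrm{CP}(\nu).$$
Jensen's inequality and the Palm (Mecke) identity ([11], Theorem 4.1) give
$$2\int\|N_u\mathrm{CP}(\nu)\|_{\mathcal C}\,\nu(du)\le2\int\mathbb E\Big\|N_u\prod_iL_{u_i}\Big\|_{\mathcal C}\nu(du)=\mathbb E\sum_i\|R_{\{i\}}\|_{\mathcal C}.$$
By Lemma 3.1 the last sum is at most $600\cdot32v$. Since $(\delta_u-I)^2=-4\delta_uN_u$, the claim follows. □

The other terms control the powers of a symmetric law $F$. Put
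$$L=\tfrac12(I+F),\qquad N=\tfrac12(I-F).$$
Both measures have total variation norm at most 1. If $u_1,\dots,u_k$ are independent with law $F$, then $\mathbb ER_J=L^{k-|J|}N^{|J|}$. Thus Lemma 3.1 implies
$$\binom kr\|L^{k-r}N^r\|_{\mathcal C}\le600(32v)^{\min(r,k-r)},\qquad1\le r\le k.\tag{3.5}$$

LEMMA 3.3. *For every symmetric law $F$ and every $n\ge0$,*
$$\|F^n-L^{2n}-(-1)^nN^{2n}\|_{\mathcal C}\le\frac{Cv^4}{n+1}.$$

PROOF. We first supplement (3.5). Fix $K$ and $u_1,\dots,u_k$, and apply (3.2) with $\pi$ concentrated at $K$. Since $\|f_K\|_2\le1$,
$$|R_J(K)|\le\|P\chi_J\|_2^2+|\langle f_K-(P\otimes P)f_K,\chi_J\otimes\chi_J\rangle|.$$
The sum of $\|P\chi_J\|_2^2$ over all $J$ is the rank of $P$, which is the number of cells. Sum over $|J|=r$, apply the Cauchy–Schwarz and Bessel inequalities to the second terms, and average over the $u_i$. This gives, for every $j\ge1$,
$$\binom kr\|L^{k-r}N^r\|_{\mathcal C}\le(e2^j)^v+\Big\{\binom kr(j+1)2^{-j}\Big\}^{1/2}.\tag{3.6}$$

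The left side in the lemma is at most 3. We may therefore assume that $n\ge C_0v^4$, for a large absolute constant $C_0$. Since $F=L^2-N^2$, it suffices to bound the sum of
$$t_s=\binom ns\|L^{2n-2s}N^{2s}\|_{\mathcal C},\qquad1\le s\le n-1.$$
Write $\sigma=\min(s,n-s)$ and $\sigma_0=n/(2048v^2)$. We use
$$\binom{2n}{2s}\ge\binom ns^2,\qquad\binom ns\ge\Big(\frac n\sigma\Big)^\sigma\ge2^\sigma.$$
If $\sigma\le\sigma_0$, then (3.5) gives
$$t_s\le600\Big(\frac{1024v^2\sigma}n\Big)^\sigma\le\frac{Cv^2}n\,\sigma2^{-\sigma}.$$
These terms sum to at most $Cv^2/n$.

If $\sigma>\sigma_0$, apply (3.6) with $n^6\le2^j<2n^6$ to obtain
$$t_s\le(2en^6)^v2^{-\sigma_0}+Cn^{-2}.$$
For $C_0$ large enough,
$$\frac{\sigma_0}v\ge\frac{C_0^{3/4}n^{1/4}}{2048}\ge\log_2(2en^8).$$
Hence $t_s\le Cn^{-2}$, and these terms sum to at most $C/n$. □

**4. Translated compound Poisson laws and approximation theorems.** We begin with a bound in terms of the index. The laws $D_a$ in (1.3) are infinitely divisible for every $a$.

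THEOREM 4.1. *Suppose that $\mathcal C$ has index $v$. Let $F$ be a symmetric law on $\mathbb R^d$, let $m\ge1$ be an integer, and put $G=\mathrm{CP}(mF^2)$. Then*
$$\|F^{2m}-G\|_{\mathcal C}\le\frac{Cv^4}m\tag{4.1}$$
*and*
$$\int\|F^{2m+1}-D_a\|_{\mathcal C}\,F(da)\le\|F^{2m}-G\|_{\mathcal C}+\frac{Cv}m.\tag{4.2}$$

For $\mathcal C=\mathcal H_1$, inequality (4.1) is a case of Arak's theorem [1].

PROOF OF THEOREM 4.1. Let $Z$ be Poisson with mean $m$. Then $G=\mathbb EF^{2Z}$ and $\mathbb E(Z+1)^{-1}\le1/m$. Fix $K\in\mathcal C$ and put $g(l)=(L^{4l}+N^{4l})(K)$. By Lemma 3.3,
$$|F^{2m}(K)-G(K)|\le|g(m)-\mathbb Eg(Z)|+\frac{Cv^4}m.$$
We have $I-L^4=N(I+L+L^2+L^3)$, and likewise with $L$ and $N$ interchanged. By (2.1) and (3.5),
$$|g(l+2)-2g(l+1)+g(l)|\le16\big(\|L^{4l}N^2\|_{\mathcal C}+\|N^{4l}L^2\|_{\mathcal C}\big)\le\frac A{(l+2)^2},$$
where $A=Cv^2$. The last inequality is trivial for $l=0$.

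The corresponding second difference of $\varphi(l)=-\log(l+1)$ is at least $(l+2)^{-2}$. Hence both $A\varphi+g$ and $A\varphi-g$ are convex on the nonnegative integers. Jensen's inequality gives
$$|\mathbb Eg(Z)-g(m)|\le A\,\mathbb E\log\frac{m+1}{Z+1}\le A\log\frac{m+1}m\le\frac Am.$$
This proves (4.1).

For (4.2), put $W=F\delta_{-a}$. By Taylor's formula,
$$D_a-FG=\delta_a\{\mathrm{CP}(W)-W\}G=\delta_a(W-I)^2G\int_0^1(1-s)\,\mathrm{CP}(sW)\,ds.$$
It follows from (2.1) that
$$\|D_a-FG\|_{\mathcal C}\le\tfrac12\|(F-\delta_a)^2G\|_{\mathcal C}.$$
Let $X_0,X_1,X_2$ be independent with law $F$. Then $(F-\delta_{X_0})^2$ is the conditional expectation, given $X_0$, of
$$(\delta_{X_1}-\delta_{X_0})(\delta_{X_2}-\delta_{X_0})=\tfrac12\big\{(\delta_{X_1}-\delta_{X_0})^2+(\delta_{X_2}-\delta_{X_0})^2-(\delta_{X_1}-\delta_{X_2})^2\big\}.$$
By symmetry, $X_i-X_l$ has law $F^2$ for $i\ne l$. Translation invariance and Lemma 3.2, with $\nu=mF^2$, now yield
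$$\int\|D_a-FG\|_{\mathcal C}\,F(da)\le\frac34\int\|(\delta_u-I)^2G\|_{\mathcal C}\,F^2(du)\le\frac{Cv}m.$$
Finally, $\|F^{2m+1}-FG\|_{\mathcal C}\le\|F^{2m}-G\|_{\mathcal C}$ by (2.1). □

We can now prove the main result.

THEOREM 4.2. *For all $n\ge1$ and $d\ge1$,*
$$\frac cn\le\psi(n,\mathcal H_d)\le\psi(n,\mathcal K_d)\le\frac{C(d)}n.$$

PROOF. The upper bound is trivial for $n=1$. For $n\ge2$ it follows from Lemma 2.4 and Theorem 4.1, on choosing $a$ so that the integrand in (4.2) does not exceed its mean.

For the lower bound we may take $d=1$, since a law can be placed on the first coordinate axis and projections preserve infinite divisibility. Let
$$F=(1-p)I+pV,\qquad V=\tfrac12(\delta_1+\delta_{-1}),\qquad p=\frac1{4n},$$
and put $\theta=p/(1-p)$. Extending the notation $\mathrm{CP}$ to signed measures, we have
$$F^n=\mathrm{CP}(\lambda),\qquad\lambda=n\sum_{l\ge1}\frac{(-1)^{l-1}\theta^l}lV^l.$$
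Here $\|\lambda\|_{\mathrm{TV}}\le1/2$, so $\|\mathrm{CP}(-\lambda)\|_{\mathrm{TV}}\le3$. Only even $l$ contribute at the point 2, and therefore
$$\lambda\{2\}\le-\frac{n\theta^2}8\le-\frac1{128n}.$$

Suppose that $D\in\mathcal D$ and $\kappa=\|F^n-D\|_{\mathcal H_1}\le1/n$. The masses of $D$ and $F^n$ at any point differ by at most $2\kappa$. Also, $F^n$ is carried by the integers, and $F^n\{|x|\ge M\}\le(np)^M=4^{-M}$ for integers $M\ge1$. Taking $M$ of order $\log n$ gives $\|D-F^n\|_{\mathrm{TV}}\le Cn^{-1}\log n$ for $n\ge2$. Thus $\beta=(D-F^n)\mathrm{CP}(-\lambda)$ has total mass zero and satisfies
$$\|\beta\|_{\mathrm{TV}}\le Cn^{-1}\log n,\qquad|\beta\{2\}|\le6\kappa.$$

For large $n$ we have $\|\beta\|_{\mathrm{TV}}\le1/2$, and so
$$D=F^n(I+\beta)=\mathrm{CP}(\lambda'),\qquad\lambda'=\lambda+\log(I+\beta).$$
In terms of positive and negative parts, $D\,\mathrm{CP}(\lambda'_-)=\mathrm{CP}(\lambda'_+)$. Uniqueness of the Lévy measure shows that $\lambda'$ is nonnegative away from zero. Hence
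$$0\le\lambda'\{2\}\le-\frac1{128n}+6\kappa+\|\beta\|_{\mathrm{TV}}^2,$$
which gives $\kappa\ge c/n$ for all large $n$.

For each of the finitely many remaining $n$, the law $F^n$ is nondegenerate with bounded support, so it is not infinitely divisible. Since $\mathcal D$ is weakly closed, its distance from $\mathcal D$ is positive. □

For half-spaces the constant grows at most linearly with $d$. When $n$ is odd, some dependence on $d$ is unavoidable.

THEOREM 4.3. *If $n$ is even, then $c/n\le\psi(n,\mathcal H_d)\le C/n$ for every $d$. If $n$ is odd, then*
$$\psi(n,\mathcal H_d)\le C\min\Big\{\frac dn,\frac1{\sqrt n}\Big\}\quad\text{for every }d,\qquad\psi(n,\mathcal H_d)\ge\frac1{50\sqrt n}\quad\text{for }d\ge5n.$$

The last bound uses an elementary fact about atoms.

LEMMA 4.4. *Let $T$ be a compound Poisson variable, without translation, taking values in $\mathbb R$ or in $\mathbb R/2\mathbb Z$. Then $\mathbb P(T=x)<0.7$ for every $x\ne0$.*

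PROOF. Let $\tau$ be the mean number of nonzero jumps, and put $q=\mathbb P(T=x)$. If $\tau\le1$, then $q\le1-e^{-1}$.

Suppose that $\tau>1$, and let $\xi$ be one further independent nonzero jump. The events $\{T=x\}$ and $\{T+\xi=x\}$ are disjoint. Adding 1 to a Poisson variable of mean 1 changes the probability of any set by at most $e^{-1}$. By convolution, the same holds for mean $\tau$. Thus
$$q-e^{-1}\le\mathbb P(T+\xi=x)\le1-q,$$
and $q\le(1+e^{-1})/2<0.7$. □

PROOF OF THEOREM 4.3. Applying (4.1) with $v=1$ to the one-dimensional projections of $F$ gives $\|F^{2m}-G\|_{\mathcal H_d}\le C/m$. With Theorem 4.2, this settles the even case. With (4.2) and Lemma 2.2, it gives the bound $Cd/n$ for odd $n$. The bound $Cn^{-1/2}$ follows by projection from Zaitsev's inequality $\|F^n-\mathrm{CP}(nF)\|_{\mathcal H_1}\le Cn^{-1/2}$, valid for all symmetric $F$ [17].

Now let $n$ be odd and $d\ge5n$. Let $F$ be uniform on the $2d$ signed coordinate vectors. Suppose that $Y$ has an infinitely divisible law $D$ with
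$$\kappa=\|F^n-D\|_{\mathcal H_d}<\frac1{50\sqrt n}.$$
For each coordinate,
$$\mathbb P(Y_i=0)\ge1-n/d-2\kappa>0.7.$$
An infinitely divisible law with an atom has no Gaussian part and has finite Lévy measure ([15], Theorem 27.4). Applying this to each coordinate, we can write $Y=a+T$ with $T$ compound Poisson. Lemma 4.4 forces $a_i=0$ for every $i$. Hence $\sum_iY_i$ is compound Poisson without translation.

Under $F^n$, the sum of the coordinates is a simple random walk at time $n$. By Chebyshev's inequality, it has mass at least $8/9$ on the odd integers in $[-3\sqrt n,3\sqrt n]$. There are at most $4\sqrt n$ of these, so
$$\mathbb P\Big(\sum_iY_i\text{ is an odd integer}\Big)\ge\frac89-8\kappa\sqrt n>0.7.\tag{4.3}$$
This contradicts Lemma 4.4 on $\mathbb R/2\mathbb Z$. □

REMARK. The approximating law in Theorem 4.2 cannot in general be symmetric, even for $d=1$. A symmetric infinitely divisible law has a positive characteristic function at $\pi$, so it gives mass at most $1/2$ to the odd integers. For odd $n$, the calculation in (4.3) shows that its distance from $\{(\delta_1+\delta_{-1})/2\}^n$ is at least $1/(50\sqrt n)$. By Lemma 4.4, the same bound holds for every untranslated compound Poisson law.

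REMARK. We have not determined the optimal dependence on $d$. Because of the exponent $2^r$ in (2.4), our constant for convex sets grows very quickly with the dimension. For half-spaces and odd $n$, Theorems 4.2 and 4.3 give the exact order when $d$ is bounded and when $d\ge5n$, and leave the transition between these regimes open.
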